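\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\Res}{\mathop{\rm Res}}
\newcommand{\s}{{\rm s}}
\newcommand{\ep}{\epsilon}
\newcommand{\cD}{{\cal D}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cS}{{\cal S}}

\title{From relativistic Calogero-Moser kernel functions to local quantum fields. The repulsive sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

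\begin{document}
\maketitle

\begin{abstract}
The soliton form factors of the quantum sine-Gordon model are multiple integrals of the kernel and weight functions of the hyperbolic relativistic Calogero-Moser system. For all couplings in the repulsive regime $4\pi<\beta^2<8\pi$, we bound these integrals uniformly in the particle number. It follows that the form factor series for the two-point functions of the exponential fields $\exp(i\kappa\beta\phi)$, $|\kappa|\le 1/2$, converge at every distance and define tempered distributions. We then construct these fields as operators on a common invariant domain, prove that the series for all of their correlation functions converge, and establish local commutativity. Thus they satisfy the Wightman axioms in Jaffe's form, with test functions of Gevrey class.
\end{abstract}

\tableofcontents

\section{Introduction}

The hyperbolic relativistic Calogero-Moser systems were introduced in order to describe the solitons of the sine-Gordon quantum field theory as interacting particles, cf.~\cite{R01}. The particle side of this correspondence is by now well understood. Halln\"as and Ruijsenaars constructed the joint eigenfunctions $J_N$ by integrating kernel functions against weight functions \cite{HR14}. They obtained factorized scattering by contour shifts, first for $N\le 3$ \cite{HR16} and then for all $N$ \cite{HR19}. Unitarity of the eigenfunction transform was proved in \cite{BDKK}.

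Much less has been proved on the field side. The bootstrap program \cite{KW78,S92} starts from the $S$-matrix of \cite{ZZ79} and produces explicit candidates for the matrix elements of the fields, called form factors \cite{S92,L97,BFKZ99}. Correlation functions are then series over the number of intermediate particles. Smirnov showed that the fields are local provided these series converge \cite{S92}, and convergence has remained the main gap in the program. Rigorous constructions are available for constant $S$-matrices, see e.g.~\cite{R82,BC19}. For rapidity-dependent scattering, the strongest result we know of is due to Kozlowski \cite{K23}. He proved convergence for the two-point functions of the sinh-Gordon model, whose $S$-matrix is a scalar. The sine-Gordon $S$-matrix is not diagonal. For such $S$-matrices the operator algebras belonging to wedge regions have been constructed \cite{LS14,AL17}, but this does not yield point-like fields.

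In this paper we close the gap for the repulsive regime. We take
\be\label{par}
a_+=2\pi,\qquad a_-=\pi\xi,\qquad b=\pi(\xi+1),\qquad \xi\equiv\frac{\beta^2}{8\pi-\beta^2}\in(1,\infty),
\ee
and write $\s(x)\equiv\sinh(x/\xi)$, $\theta_{jl}\equiv\theta_j-\theta_l$. With $G$ the hyperbolic gamma function, the kernel, weight and scattering functions of \cite{HR16} are built from
\be\label{Kwu}
K(x)\equiv\frac{G(x-ib/2)}{G(x+ib/2)},\qquad w(x)\equiv 4\sinh(x)\,\s(x),\qquad u(x)\equiv-\frac{K(x+i\pi/2)}{K(x-i\pi/2)}.
\ee
We need one further even function $h$, defined in Appendix~A. These functions are linked by
\be\label{chain}
h(x+i\pi/2)h(x-i\pi/2)K(x)=1,\qquad K(x+i\pi/2)K(x-i\pi/2)w(x)=1 .
\ee
The soliton and antisoliton are the basis vectors $e_\pm$ of $V\equiv\C^2$. The $S$-matrix is $S(x)\equiv-u(x)R(x)$, where $R(x)$ fixes $e_\pm\otimes e_\pm$ and
\be
R(x)\,e_\pm\otimes e_\mp=\frac{\s(i\pi)}{\s(i\pi-x)}\,e_\pm\otimes e_\mp+\frac{\s(x)}{\s(i\pi-x)}\,e_\mp\otimes e_\pm .
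\ee

Section~2 deals with the form factors. Let $\ep\in\{+,-\}^N$ have its minus signs at $i_1<\dots<i_n$, and set
\begin{multline}\label{I}
I_\ep(\theta,z)\equiv\prod_{j<l}h(\theta_{jl}-i\pi)\prod_{\mu<\nu}w(z_\mu-z_\nu-i\pi)\\
\times\prod_{\mu=1}^n\Big[\varphi(z_\mu-\theta_{i_\mu})\prod_{j<i_\mu}K(\theta_j-z_\mu-i\pi)\prod_{j>i_\mu}K(z_\mu-\theta_j-i\pi)\Big],
\end{multline}
where $\varphi(x)\equiv K(x-i\pi)/\s(x+i\pi/2)$. Fixing $\kappa\in[-1/2,1/2]$, we define $F_N(\theta)\in V^{\otimes N}$ by its components
\be\label{F}
F_\ep(\theta)\equiv\gamma^n\int dz\,\exp\Big(\kappa\sum_j\theta_j-2\kappa\sum_\mu z_\mu\Big)I_\ep(\theta,z),\qquad N=2n,
\ee
with $F_\ep\equiv0$ for $N\ne 2n$ and $F_0\equiv 1$. The contours and the constant $\gamma$ are specified in Subsection~2.1. Up to notation and normalization, this is Lukyanov's formula \cite{L97} for the field $\exp(i\kappa\beta\phi)$; see also \cite{JM96,BFKZ99}.

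Our first main result (Theorem~\ref{Thm:bound}) is the estimate
\be\label{bound}
\|F_N(\theta)\|\le C^N\exp\Big(\tfrac12\max_{j,l}\theta_{jl}-c\,\cN(\theta)\Big),\qquad\theta\in\R^N,
\ee
where $\cN(\theta)$ is the number of pairs $(j,l)$ with $|\theta_{jl}|\le1$. To prove it we move the contours to the real line and collect the residues, much as in \cite{HR16}. The modulus of each term is then the Boltzmann weight of a gas with three species. Its interaction turns out to be positive definite, because a certain $3\times3$ determinant factorizes. (Kozlowski also uses a gas, but of a different kind.) Convergence of the two-point series at all distances follows, together with a power bound at short distances.

Section~3 is concerned with the fields. Their matrix elements involve singular boundary values of $F_N$, about which \eqref{bound} says nothing directly. We control them by a recursion that combines a Cauchy formula in the boost parameter with two different expansions of the same field. This leads to our second main result (Theorem~\ref{Thm:fields}): the smeared fields $\Phi^\kappa(f)$ and their adjoints leave a dense domain invariant, and
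\be
[\Phi^{\kappa}(f),\Phi^{\kappa'}(f')]=0
\ee
when $f$ and $f'$ have spacelike separated supports. The fields act on the space of all soliton-antisoliton states. By \cite{HR19,BDKK}, the dynamics on its $N$-soliton subspace is unitarily equivalent to that of the $N$-particle relativistic Calogero-Moser system with parameters \eqref{par}.

The results have the following limits. We prove temperedness for the two-point functions, whereas for the higher ones we need Gevrey test functions, as in Jaffe's framework \cite{J67}. We do not prove that the fields generate all neutral states from the vacuum, and we do not compare them with a functional integral construction. The attractive regime $\xi<1$ is not treated.

\section{The form factors}

\subsection{Analyticity and bootstrap equations}

We call the poles of $K$ in the upper and lower half plane ascending and descending, resp. The function $\varphi$ is even; we call its poles $-i\pi/2+ip$ ascending and its poles $i\pi/2-ip$ descending. Here and below $p\in2\pi\N+\pi\xi\N$, so that $p=0$ or $p>\pi$. Accordingly, the $z_\mu$-poles of \eqref{I} lie among the points
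\be\label{poles}
\begin{array}{lll}
\text{ascending:}&\theta_j-i\pi/2+ip\ \ (j\le i_\mu),&\theta_j+3i\pi/2+ip\ \ (j>i_\mu),\\[2pt]
\text{descending:}&\theta_j+i\pi/2-ip\ \ (j\ge i_\mu),&\theta_j-3i\pi/2-ip\ \ (j<i_\mu).
\end{array}
\ee
The $z_\mu$-contour in \eqref{F} has horizontal tails, and passes below the ascending and above the descending poles. Since $w$ is entire, the contours can be chosen independently. With $\rho$ the residue of $\varphi$ at $i\pi/2$, we put
\be\label{gamma}
\gamma\equiv-1/\big(4\pi^2\rho^2\,\s(i\pi)h(0)\big).
\ee
We also write $\omega_\pm\equiv\exp(\pm2\pi i\kappa)$, and let $S_j$ denote $S$ acting on the factors $j,j+1$ of $V^{\otimes N}$.

The equations in the next proposition are known \cite{L97,JM96,BFKZ99}. We include a proof in order to fix conventions, and because we need the residues in a split form.

\begin{proposition}\label{Prop:ax}
(i) The function $F_N$ is meromorphic and depends only on the differences $\theta_{jl}$. In the tube
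\be\label{tube}
\im\theta_1\ge\dots\ge\im\theta_N\ge\im\theta_1-2\pi
\ee
it has at most simple poles, located at $\theta_{jl}=i\pi$. For fixed $N$, each of its derivatives is bounded there by $Ce^{C|\theta|}d^{-C}$, where $d\equiv\min(1,\min_{j,l}|\theta_{jl}-i\pi|)$.

(ii) We have
\begin{gather}
F_N(\dots,\theta_j,\theta_{j+1},\dots)=S_j(\theta_j-\theta_{j+1})F_N(\dots,\theta_{j+1},\theta_j,\dots),\label{exch}\\
F_{\ep_1\dots\ep_N}(\theta_1+2\pi i,\theta_2,\dots,\theta_N)=\omega_{\ep_1}F_{\ep_2\dots\ep_N\ep_1}(\theta_2,\dots,\theta_N,\theta_1).\label{cyc}
\end{gather}

(iii) For distinct real $\theta_1,\dots,\theta_N$ we have
\be
2\pi i\Res_{\zeta=\theta_j+i\pi}F_{N+1}(\zeta,\theta)=A^j(\theta)+B^j(\theta).
\ee
Each of the families $A^j$, $B^j$ obeys \eqref{exch} in the variables $\theta$, with the label $j$ following its rapidity, and
\be\label{AB}
\begin{split}
A^1_{\ep_0\dots\ep_N}&=-\delta_{\ep_0,-\ep_1}F_{\ep_2\dots\ep_N}(\theta_2,\dots,\theta_N),\\
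B^N_{\ep_0\dots\ep_N}&=\omega_{\ep_0}\delta_{\ep_0,-\ep_N}F_{\ep_1\dots\ep_{N-1}}(\theta_1,\dots,\theta_{N-1}).
\end{split}
\ee
\end{proposition}

\begin{proof}
By \eqref{as}, the integrand is $O(\exp(-\sum_\mu|z_\mu|/\xi))$ on the contour tails, with a constant that grows at most exponentially in $\theta$. In the tube the $h$-factors are regular, and \eqref{poles} shows that an ascending pole meets a descending one only when $\theta_{jl}=i\pi$. As a contour we can take a horizontal line together with loops around the misplaced poles, staying at a distance of order $d$ from all poles. This proves (i), apart from the order of the poles.

We prove \eqref{exch} for the symmetrized integrand
\be
\cI_{N,n}(\theta,z)\equiv\sum_{\pi\in S_n}\sum_\ep I_\ep(\theta,\pi z)\,e_{\ep_1}\otimes\dots\otimes e_{\ep_N},
\ee
where $\ep$ has $n$ minus signs and $n\le N$ is arbitrary. Denote the two rapidities by $\theta_1,\theta_2$. By \eqref{chain} we have $h(\theta_{12}-i\pi)=-u(\theta_{12})h(\theta_{21}-i\pi)$, which settles the case of two plus signs. Next, substitute $K(x-i\pi)=\varphi(x)\s(x+i\pi/2)$; the product of all $\varphi$'s is symmetric. For one minus sign the claim reduces to
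\[
\s(i\pi-\theta_{12})\,\s(z-\theta_2+i\pi/2)=\s(i\pi)\,\s(z-\theta_1+i\pi/2)+\s(\theta_{12})\,\s(\theta_2-z+i\pi/2)
\]
and its image under $(z,\theta_1,\theta_2)\to-(z,\theta_2,\theta_1)$. For two minus signs, with variables $z,z'$, the relevant factor is
\[
w(z-z'-i\pi)\,\s(z-\theta_2+i\pi/2)\,\s(\theta_1-z'+i\pi/2).
\]
Under $\theta_1\leftrightarrow\theta_2$ it changes by a multiple of
\be\label{odd}
w(x-i\pi)\,\s(x+i\pi),\qquad x=z-z'.
\ee
This function is odd, so it drops out of $\cI_{N,n}$.

For $\ep_1=+$, \eqref{cyc} follows from the evenness of $h$ and $K$. For $\ep_1=-$ we also shift $z_1$ by $2\pi i$ and use the evenness of $w$.

Now let $l<j$ and let $\varepsilon\equiv\theta_{lj}-i\pi$ be small, the rapidities being otherwise generic. The $z_\mu$-contour is pinched at the descending pole $\theta_j+i\pi/2$ if $l\le i_\mu\le j$; we call this pole inner. It is pinched at $\theta_l+i\pi/2$ if $i_\mu\le l$, and at $\theta_l-3i\pi/2$ if $i_\mu\ge j$; we call these poles outer. We move all contours across these descending poles. Each residue costs a factor $1/\varepsilon$. Terms with two inner or two outer residues vanish, since $w=0$ on $i\pi\mathbb Z$. A term with one residue of each kind contains $w(\pm\varepsilon)=O(\varepsilon^2)$ and is regular. Hence the pole is simple, and its residue is the sum of an inner part and an outer part. These define $A^j$ and $B^j$. They obey \eqref{exch} separately, because $\cI_{N,n}$ does.

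We compute the inner part for $l=1$, $j=2$. It vanishes for $\ep_1=\ep_2=+$. For $\ep_1=\ep_2=-$ the residues in $z_1$ and $z_2$ cancel at order $1/\varepsilon$, as \eqref{odd} is odd. For $\ep_1=-\ep_2$ we set $z_1=\theta_2+i\pi/2$. By \eqref{chain}, the factors linking $\theta_1,\theta_2,z_1$ to any other variable multiply to $1$ at $\varepsilon=0$. What remains is the form factor of the other rapidities, multiplied by
\[
-2\pi i\gamma\rho^2\,\s(i\pi)h(0)/\varepsilon=-1/(2\pi i\varepsilon).
\]
This gives $A^1$. Finally, the substitution leading to \eqref{cyc} turns the outer poles for the pair $(\zeta,\theta_N)$ into the inner poles for the pair $(\theta_N+2\pi i,\zeta)$. Thus the formula for $B^N$ follows from the one for $A^1$.
\end{proof}

\subsection{A uniform bound}

From now on $C$ and $c$ denote positive constants that do not depend on particle numbers.

Consider real points $x_i$ of types $\alpha_i\in\{1,2,3\}$. The three types carry the charges
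\be
q=(q_1,q_2,q_3)^T\equiv(1,-1,-2)^T,
\ee
and we define pair functions $g_{\alpha\alpha'}=g_{\alpha'\alpha}$ by
\be\label{g}
\begin{gathered}
g_{11}=g_{22}\equiv|h(x+i\pi)|,\qquad g_{33}\equiv|w(x+i\pi)|,\\
g_{12}\equiv1/h(x),\qquad g_{13}\equiv|K(x+i\pi)|,\qquad g_{23}\equiv1/K(x).
\end{gathered}
\ee
The weight of a configuration is
\be
{\cal W}\equiv\exp\Big(\frac12\Big|\sum_iq_{\alpha_i}x_i\Big|\Big)\prod_{i<i'}g_{\alpha_i\alpha_{i'}}(x_i-x_{i'}).
\ee

\begin{lemma}\label{Lem:gas}
For distinct real $\theta_1,\dots,\theta_N$ we have $\|F_N(\theta)\|\le C^N\sup{\cal W}$. The supremum is over the configurations of total charge zero whose points of types $1$ and $2$ are $\theta_1,\dots,\theta_N$.
\end{lemma}

\begin{proof}
We replace $I$ by $\cI_{N,n}/n!$ in \eqref{F}. Since $\xi>1$, each contour can be taken to be $\R$ together with small circles around the points $\theta_j\pm i\pi/2$.

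Only terms with $i_1=1$ have a pole at $\theta_1+i\pi/2$. Using \eqref{chain}, we get
\be\label{res}
\Res_{z_1=\theta_1+i\pi/2}\cI_{N,n}=\frac{\rho\,e_-\otimes\cI_{N-1,n-1}}{\prod_{l>1}h(\theta_{1l})\prod_{\nu>1}K(\theta_1-z_\nu)},
\ee
where $\cI_{N-1,n-1}$ depends on the remaining variables. In the same way,
\be\label{res2}
\Res_{z_n=\theta_N-i\pi/2}\cI_{N,n}=\frac{-\rho\,\cI_{N-1,n-1}\otimes e_-}{\prod_{l<N}h(\theta_{Nl})\prod_{\nu<n}K(\theta_N-z_\nu)}.
\ee
For any other $\theta_j$ we first move it to the left or right end by \eqref{exch}. This multiplies the result by a unitary matrix that is independent of $z$. The factors $1/K$ have no poles for $|\im z_\nu|\le\pi/2$, so we can iterate.

There are at most $3^N$ ways to choose the poles. A choice of $r$ poles yields $1/(n-r)!$ times an integral over $\R^{n-r}$ involving $\cI_{N-r,n-r}$, and the latter is a sum of at most $2^N(n-r)!$ terms \eqref{I}. Assign type 2 to the $r$ rapidities at which a residue was taken, type 1 to the other rapidities, and type 3 to the remaining $z_\mu$. The total charge is zero.

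The moduli of the pair factors are given by \eqref{g}. For two points of type 2 this follows from $1/(h(x)K(x\pm i\pi/2))=h(x\pm i\pi)$. The exponential in \eqref{F} has modulus $\exp(\kappa\sum q_{\alpha_i}x_i)$. Finally, each remaining $z_\mu$ carries an extra factor $1/|\s(z_\mu-\theta_{i_\mu}+i\pi/2)|$, whose integral over $\R$ is a finite constant.
\end{proof}

We now pass to Fourier space. A function $g$ is said to have symbol $\hat g$ if
\be\label{symb}
\log g(x)=-\int_0^\infty\Big(\hat g(t)\cos tx-\frac{g_0}t\Big)\frac{dt}t,\qquad g_0\equiv\lim_{t\to0}t\hat g(t).
\ee
We introduce
\be\label{sigma}
B\equiv\frac{\pi t}2,\quad A\equiv\xi B,\quad \sigma\equiv\frac{1+\coth A\tanh B}2,\quad \tau\equiv1+(\sigma-1)\cosh2B.
\ee
At $t=0$ both $\sigma$ and $\tau$ equal $\sigma_0\equiv(\xi+1)/2\xi>1/2$. As shown in Appendix~A, the symbols of the functions \eqref{g} form the matrix
\be\label{M}
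M(t)=\begin{pmatrix}
\sigma\coth2B&-\sigma/\sinh2B&-\tau/\sinh B\\
-\sigma/\sinh2B&\sigma\coth2B&\sigma/\sinh B\\
-\tau/\sinh B&\sigma/\sinh B&2\tau\coth B
\end{pmatrix}.
\ee

\begin{lemma}\label{Lem:pos}
There exist $\varepsilon,c,\lambda>0$ such that
\be\label{pos}
M_\varepsilon(t)\equiv M(t)-(1-e^{-\varepsilon t}){\bf 1}\ \ge\ e^{-2\lambda t^2}\Big(\frac{qq^T}{2\pi t}+ct{\bf 1}\Big),\qquad t>0.
\ee
\end{lemma}

\begin{proof}
The first two leading minors of $M$ are $\sigma\coth2B$ and $\sigma^2$. The upper $2\times2$ block has eigenvectors $(1,\pm1)$ with eigenvalues $\sigma(\tanh B)^{\pm1}$, so that
\[
\det M=2\sigma^2\tau\coth B-\frac{\sigma}{2\sinh^2B}\big[(\sigma-\tau)^2\coth B+(\sigma+\tau)^2\tanh B\big].
\]
Inserting $\tau-\sigma=2(\sigma-1)\sinh^2B$ and using \eqref{ids}, we obtain
\be\label{det}
\det M=2\sigma(\sigma+\tau-1)\tanh B=2\sigma\tanh B\,\frac{\cosh(A-B)\sinh B}{\sinh A}>0 .
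\ee
Hence $M(t)$ is positive definite for all $t>0$.

For $t\to0$ we have $M=\sigma_0qq^T/\pi t+tM_1+O(t^3)$. On $q^\perp$ the form $M_1$ is nonnegative, and it is nondegenerate there because \eqref{det} is of exact order $t$. Since $\sigma_0>1/2$, there are $t_1,c>0$ with $M\ge qq^T/2\pi t+2ct{\bf 1}$ for $t\le t_1$. This gives \eqref{pos} on $(0,t_1]$ whenever $\varepsilon\le c$.

For $t\to\infty$ the matrix $M$ tends to ${\bf 1}$ exponentially fast; for $M_{33}$ this follows from \eqref{ids} and $\xi>1$. Hence for $\varepsilon$ small enough we have $M_\varepsilon\ge c'e^{-\varepsilon t}{\bf 1}$ on $[t_1,\infty)$. It remains to take $\lambda$ large.
\end{proof}

The next proof is a version of Onsager's stability argument \cite{O39}.

\begin{theorem}\label{Thm:bound}
For every $\xi>1$ there are constants $C,c>0$ such that \eqref{bound} holds for all $N$, all $\theta\in\R^N$ and all $\kappa\in[-1/2,1/2]$.
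\end{theorem}

\begin{proof}
By continuity and Lemma~\ref{Lem:gas}, it suffices to bound ${\cal W}$. We increase ${\cal W}$ by multiplying each $g_{\alpha\alpha}(x)$ by $(1+\varepsilon^2/x^2)^{1/2}$. The new pair functions have symbol matrix $M_\varepsilon$, and they are finite and nonzero at $x=0$. We may therefore include the terms $i=i'$ at the cost of a factor $C^N$.

Let $\varrho_\alpha$ be the counting measure of the points of type $\alpha$, and let $\hat\varrho(t)\in\C^3$ be the vector of Fourier transforms. The subtractions in \eqref{symb} cancel, since the total charge vanishes. Thus
\be\label{en}
\log\prod_{i<i'}g_{\alpha_i\alpha_{i'}}(x_i-x_{i'})\le CN-\frac12\int_0^\infty\hat\varrho^{\,*}M_\varepsilon\hat\varrho\,\frac{dt}t .
\ee
Let $Q(x)$ be the total charge to the right of $x$. It is integer-valued, has compact support, and satisfies $\int Q=\sum q_{\alpha_i}x_i$. Let $\chi$ be the Gaussian probability density with Fourier transform $\exp(-\lambda t^2)$. By \eqref{pos} and the Plancherel relation, \eqref{en} implies
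\be\label{en2}
\log{\cal W}\le CN+\frac12\int|Q|-\frac14\|\chi*Q\|_2^2-c\|\chi*(\varrho_1+\varrho_2)\|_2^2 .
\ee
The last squared norm is at least $c\,\cN(\theta)$.

Next, put $v\equiv2\,{\rm sgn}\,Q$. Since $\|\chi*Q-Q\|_1\le CN$, we have
\[
\frac14\|\chi*Q\|_2^2\ge\frac12\int v\,(\chi*Q)-\frac14\int v^2\ge\int_{Q\ne0}(|Q|-1)-CN .
\]
Therefore the two middle terms in \eqref{en2} add up to at most $CN$ plus half the measure of the set where $|Q|=1$. Now $Q$ is even outside $[\min\theta_j,\max\theta_j]$, and so \eqref{bound} follows.
\end{proof}

We take the soliton mass to be $1$, so that the energy is $H\equiv\sum_j\cosh\theta_j$.

\begin{corollary}\label{Cor:two}
There are $k_0\in\N$ and $c>0$ such that
\be\label{L2}
\frac1{N!}\int_{\R^N}d\theta\,\frac{\|F_N(\theta)\|^2}{(1+H)^{2k}}\le2^{-N}\exp(-2c\sqrt k\,N),\qquad k\ge k_0,\ N\ge0 .
\ee
The two-point series at spacelike distance $r$,
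\be\label{two}
\sum_{N\ge0}\frac1{N!}\int_{\R^N}d\theta\,\|F_N(\theta)\|^2e^{-rH},
\ee
converges for every $r>0$. Its terms are $O(\exp(-cN^2/\log N))$, and its sum is $O(r^{-2k_0})$ for $r\to0$.
\end{corollary}

\begin{proof}
Put $L\equiv\max|\theta_j|$. Then $\cN\ge N^2/(2L+1)$, $1+H\ge e^{(L+1)/4}$, and $\int e^{-2L}d\theta=N!$. Hence the left-hand side of \eqref{L2} is at most
\[
C^N\sup_{L\ge0}\exp\Big(4L-\frac{cN^2}{L+1}-\frac{k(L+1)}2\Big).
\]
For large $k$, \eqref{L2} follows from the inequality between the arithmetic and geometric means. This implies convergence of \eqref{two} and the bound for $r\to0$. To estimate the individual terms, replace $k(L+1)/2$ by $r\cosh L$, and treat $L\le3\log N$ and $L>3\log N$ separately.
\end{proof}

By \eqref{L2}, the spectral measure of the two-point function has polynomial growth, so this function is a tempered distribution.

\section{The step from form factors to fields}

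\subsection{Two expansions of the field}

We use the framework of \cite{LS14}. Let $\cH_N\subset L^2(\R^N;V^{\otimes N})$ consist of the functions satisfying
\[
\psi(\dots,\theta_j,\theta_{j+1},\dots)=S_j(\theta_{j+1}-\theta_j)\psi(\dots,\theta_{j+1},\theta_j,\dots),
\]
and let $P$ be the orthogonal projection on $\cH_N$. The space $\cH\equiv\bigoplus\cH_N$ contains the vacuum $\Omega=1\in\cH_0$ and carries the usual representation of the Poincar\'e group. We let $\Gamma$ be the unitary operator that multiplies $\psi_\ep$ by $\prod_j\omega_{\ep_j}$. Sesquilinear forms will be defined on the space $\cS$ of smooth finite-particle vectors all of whose derivatives decay faster than any exponential.

For $g:\R\to V$ and $\psi\in\cH_N$ we set
\[
Z(g)\psi\equiv\sqrt{N+1}\,P(g\otimes\psi),\qquad (Y(g)\psi)(\theta)\equiv\sqrt N\sum_{a=\pm}\int d\zeta\,g_{-a}(\zeta)\psi_{a\,\cdot}(\zeta,\theta).
\]
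The operators $Z'(g)$, $Y'(g)$ are defined in the same way, with the last tensor factor in place of the first. Let $\cG_\pm$ consist of the functions that are holomorphic for $0<\pm\im\zeta<\pi$ and smooth up to the boundary, with the same decay as above. Their intersection contains the span $\cG_0$ of the functions $\exp(-(\zeta-\zeta_0)^2)e_\pm$, $\zeta_0\in\C$. Writing $g^y\equiv g(\cdot+iy)$, we define the wedge-local fields
\be
\phi_L(g)\equiv Z(g)+Y(g^\pi),\ \ g\in\cG_+,\qquad\phi_R(g)\equiv Z'(g)+Y'(g^{-\pi}),\ \ g\in\cG_- .
\ee

Moving a particle with rapidity $\zeta$ past $l$ others produces the map
\[
S_l(\zeta-\lambda_l)\cdots S_1(\zeta-\lambda_1):V\otimes V^{\otimes l}\to V^{\otimes l}\otimes V .
\]
Let $U_{a'a}(\zeta)$ be its entries, which are operators on $V^{\otimes l}$. They are holomorphic and bounded near the strip $0\le\im\zeta\le\pi$. For real $\zeta$, the crossing relation \eqref{crossS} gives
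\be\label{cross}
U_{a'a}(\zeta+i\pi)=U_{-a',-a}(\zeta)^* .
\ee
A contour shift based on \eqref{cross} yields $[\phi_L(g),\phi_R(g')]=0$, cf.~\cite{LS14}.

For $0\le\im\zeta\le2\pi$, $\im\zeta\ne\pi$, let $T_{m,n}(\zeta)$ be the form from $\cH_n$ to $\cH_m$ with kernel
\be
\frac1{\sqrt{m!\,n!}}F_{-\ep_m\dots-\ep_1\,\ep'_1\dots\ep'_n}(\theta_m+\zeta,\dots,\theta_1+\zeta,\eta_1,\dots,\eta_n).
\ee
By Proposition~\ref{Prop:ax}(i), the boundary values $T^\pm_{m,n}\equiv T_{m,n}(i\pi\mp i0)$ exist as continuous forms on $\cS$. We define forms $\Phi$ and $\Phi'$ by their blocks
\be\label{Phi}
\begin{split}
\Phi_{m,n}&\equiv\sum_{l\ge0}\binom ml^{1/2}\binom nl^{1/2}P\,({\bf 1}^{\otimes l}\otimes T^+_{m-l,n-l})\,P,\\
\Phi'_{m,n}&\equiv\sum_{l\ge0}\binom ml^{1/2}\binom nl^{1/2}P\,(\Gamma T^-_{m-l,n-l}\otimes{\bf 1}^{\otimes l})\,P .
\end{split}
\ee
The form $\Phi=\Phi^\kappa$ is the field at the origin. It conserves the total charge $\sum\ep_j$, and it is boost invariant. Both forms have the same vacuum row,
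\be\label{row}
\ell(\psi)\equiv\langle\Omega,\Phi\psi\rangle=\langle\Omega,\Phi'\psi\rangle=\sum_N\frac1{\sqrt{N!}}\int d\theta\sum_\ep F_\ep(\theta)\psi_\ep(\theta).
\ee
Expansions of this type go back to \cite{S92,La94}. For scalar $S$-matrices, their relation to wedge-local fields is analyzed in \cite{BC15}.

\begin{proposition}\label{Prop:comm}
As forms on $\cS$, we have $[\Phi,\phi_L(g)]=0$ for $g\in\cG_+$ and $[\Phi',\phi_R(g)]=0$ for $g\in\cG_-$. Moreover, $\Phi'=\Gamma\Phi$.
\end{proposition}

\begin{proof}
In $\Phi Z(g)\psi$ the created particle either belongs to the $l$ spectators in \eqref{Phi}, or is moved past them into the first incoming slot of $T^+$. The terms of the first kind add up to $Z(g)\Phi\psi$. Hence
\begin{multline}\label{comm}
\langle\chi,[\Phi,Z(g)]\psi\rangle=\sum_{l,m,n}\frac{\sqrt{(l+m)!(l+n)!}}{l!\,m!\,n!}\sum_{a,a'}\int d\zeta\,d\lambda\,d\theta\,d\eta\ g_a(\zeta)\\
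\times\langle\chi(\lambda,\theta),U_{a'a}(\zeta)\psi(\lambda,\eta)\rangle\,F_{\cdots a'\cdots}(\theta_m+i\pi-i0,\dots,\theta_1+i\pi-i0,\zeta,\eta).
\end{multline}
Here the inner product is in $V^{\otimes l}$, and the indices belonging to $\theta$ and $\eta$ are contracted with those of $F$. We shift $\zeta$ to $\R+i\pi-i0$. The argument of $F$ stays in the tube \eqref{tube} and meets no pole. By \eqref{cross}, the result is the analogous expression for $\langle\chi,[Y(g^\pi),\Phi]\psi\rangle$. This proves the first claim.

By \eqref{cyc}, the kernel of $\Gamma T^-_{m,n}$ involves $F(\eta,\theta_m-i\pi+i0,\dots,\theta_1-i\pi+i0)$. The second claim is therefore the mirror image of the first.

Now let $g\in\cG_0$ and $(\omega g)_a\equiv\omega_ag_a$. In $\ell(Z(g)\psi)$ we shift the rapidity of the created particle by $2\pi i$. By \eqref{cyc}, the shifted integral is $\ell(Z'(\omega g^{2\pi})\psi)$. By the exchange symmetry, all residues $A^j$ contribute equally, and so do all $B^j$. Using \eqref{AB}, their totals are $-\ell(Y(g^\pi)\psi)$ and $\ell(Y'(\omega g^\pi)\psi)$, resp. Thus
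\be\label{one}
\ell(\phi_L(g)\psi)=\ell(\phi_R(\omega g^{2\pi})\psi).
\ee

Polynomials in the $\phi_L(g)$, $g\in\cG_0$, generate a dense subspace of $\cS$ from $\Omega$, and this set of operators is closed under adjoints. Hence a continuous form commuting with all of them is determined by its vacuum row. We apply this to
\[
\Xi\equiv\Phi\,\phi_R(\omega g^{2\pi})-\phi_R(g^{2\pi})\,\Phi .
\]
The operators $\phi_R(g^{2\pi})$ and $\phi_L(g)$ have the same vacuum row, and the latter commutes with $\Phi$. So the vacuum row of $\Xi$ vanishes by \eqref{one}, and $\Xi=0$. This means that $\Gamma\Phi$ commutes with all $\phi_R(g)$, $g\in\cG_0$. The same holds for $\Phi'$, and the two forms have the same vacuum row. By the same uniqueness argument they are equal.
\end{proof}

\subsection{Energy bounds}

For a form $T$ we write $\|T\|_k\equiv\|(1+H)^{-k}T(1+H)^{-k}\|$.

\begin{proposition}\label{Prop:H}
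There are $C,c>0$ such that for all $k\ge k_0$ and $m,n\ge0$,
\be\label{Hb}
\|\Phi_{m,n}\|_k\le\big(Ce^{k^2}(m+n+1)\big)^{\min(m,n)+1}\exp\big(-c\sqrt k\,|m-n|\big).
\ee
\end{proposition}

\begin{proof}
Put $N\equiv m+n$, $d\equiv\min(m,n)$ and $E\equiv\exp(-c\sqrt k|m-n|)$. By \eqref{cyc}, the kernels of $T_{m,n}(0)$ and $T_{m,n}(2\pi i)$ involve $F_N$ at real points only. Estimating Hilbert-Schmidt norms by \eqref{L2}, we obtain
\be\label{ends}
\|T_{m,n}(0)\|_k\le E,\qquad\|T_{m,n}(2\pi i)\|_k\le E .
\ee
Next, we compare the two sides of $\Phi=\Gamma^{-1}\Phi'$. The terms with $l=0$ are $T^+_{m,n}$ and $T^-_{m,n}$, and adding spectators does not increase $\|\cdot\|_k$. Setting $a_{m,n}\equiv\max_\pm\|T^\pm_{m,n}\|_k$, we deduce
\be\label{jump}
\|T^+_{m,n}-T^-_{m,n}\|_k\le2\sum_{l=1}^dN^la_{m-l,n-l}.
\ee

Thus $T_{m,n}(\zeta)$ is bounded on the edges of the strip $0\le\im\zeta\le2\pi$, and its jump across the middle line is controlled by smaller particle numbers. Let $\Lambda_t$ be the boost that adds $t$ to all rapidities, so that $T(\zeta+t)=\Lambda_tT(\zeta)$. With $D(\zeta)\equiv\exp(-\zeta^2)/2\pi i\zeta$, Cauchy's formula on the two half strips reads
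\begin{multline}\label{Cauchy}
T(\zeta)=\int_\R dt\,\Lambda_t\Big[D(t-\zeta)T(0)-D(t+2\pi i-\zeta)T(2\pi i)\\
-D(t+i\pi-\zeta)(T^+-T^-)\Big].
\end{multline}
It is valid for matrix elements between vectors in $\cS$, since these are continuous up to the edges of each half strip and grow at most exponentially.

For $0<|y|\le2\pi$, the Fourier transform of $D(\cdot+iy)$ is bounded uniformly in $y$. By the spectral theorem, the same is true for the operator $\int D(t+iy)\Lambda_tdt$. Furthermore,
\[
\|(1+H)^{-k}\Lambda_t(1+H)^k-\Lambda_t\|\le e^{k|t|}-1,
\]
and the integral of $|D(t+iy)|(e^{k|t|}-1)$ is at most $Ce^{k^2}$. Hence each of the three integrals in \eqref{Cauchy} increases $\|\cdot\|_k$ by at most a factor $Ce^{k^2}$.

Letting $\zeta\to i\pi\mp i0$ and using \eqref{ends} and \eqref{jump}, we arrive at
\[
a_{m,n}\le Ce^{k^2}\Big(E+\sum_{l=1}^dN^la_{m-l,n-l}\Big),
\]
where we may assume $C\ge1$. Induction on $d$, with $m-n$ fixed, gives
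\[
a_{m,n}\le E\big(4Ce^{k^2}(N+1)\big)^{d+1}.
\]
Substituting this in \eqref{Phi} and summing a geometric series, we obtain \eqref{Hb}.
\end{proof}

\subsection{Invariant domain and locality}

Let $\cJ$ be the space of smooth, compactly supported functions on $\R^2$ whose derivatives of order $j\ge1$ are bounded by $(Cj)^{Cj}$, for some $C$ depending on the function. This is the union of the Gevrey classes, and it contains partitions of unity. Let $\cD$ consist of the vectors $\psi\in\cH$ for which there are $C,\delta>0$ with
\be\label{D}
\|(1+H)^j\psi_n\|\le(Cj)^{Cj}\exp(-n^{1+\delta}),\qquad j\ge1,\ n\ge0 .
\ee
It is dense and Poincar\'e invariant, and it contains $\Omega$. We denote the translate of $\Phi^\kappa$ by $\Phi^\kappa(x)$, and set $\Phi^\kappa(f)\equiv\int f(x)\Phi^\kappa(x)dx$.

We need one result from the literature. Consider the functions
\be\label{wedge}
g_\pm(\theta)=\int dx\,v_\pm(x)\exp(ix_0\cosh\theta-ix_1\sinh\theta),\qquad v_-=\overline{v_+}\in C_0^\infty(\R^2).
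\ee
They lie in $\cG_+$ when $v$ is supported in the left wedge $x_1<-|x_0|$, and in $\cG_-$ when it is supported in the right wedge $x_1>|x_0|$. Let $\cM_L$ and $\cM_R$ be the von Neumann algebras generated by the corresponding unitaries $\exp(i\phi_L(g))$ and $\exp(i\phi_R(g))$, resp. Suppose that the $S$-matrix is unitary, PCT invariant, crossing symmetric, bounded and holomorphic in the physical strip, and satisfies the Yang-Baxter equation. Then one has wedge duality,
\be\label{dual}
\cM_L'=\cM_R,
\ee
see \cite[Section~3]{AL17} and also \cite{CL23}. These hypotheses hold for the sine-Gordon $S$-matrix with $\xi>1$.

\begin{theorem}\label{Thm:fields}
Let $\xi>1$, $\kappa,\kappa'\in[-1/2,1/2]$ and $f,f'\in\cJ$.

(i) The form $\Phi^\kappa(f)$ and its adjoint define operators that map $\cD$ into $\cD$. They transform as scalars under the Poincar\'e group, and the form factors of $\Phi^\kappa$ are given by \eqref{F} and \eqref{row}.

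(ii) For any product of such operators, the expansion of its vacuum expectation value over the intermediate particle numbers converges absolutely.

(iii) If $f$ and $f'$ have spacelike separated supports, then $\Phi^\kappa(f)$ commutes on $\cD$ with $\Phi^{\kappa'}(f')$ and with its adjoint.
\end{theorem}

\begin{proof}
The commutator of $H$ with $\Phi(f)$ is $\pm i\Phi(\partial_0f)$. We use this to move $(1+H)^{j+k}$ through $\Phi(f)$. For $\psi$ satisfying \eqref{D}, this yields
\be\label{step}
\|(1+H)^j\Phi(f)_{m,n}\psi_n\|\le(Cj)^{Cj}(Ck)^{Ck}\,\|\Phi_{m,n}\|_k\exp(-n^{1+\delta}),
\ee
where $C$ now depends on $f$ and $\psi$. We may assume $\delta\le1$, and we choose $k\equiv k_0+\lceil m^{\delta/8}\rceil$. By \eqref{Hb}, the logarithm of the factor multiplying $(Cj)^{Cj}$ is at most
\be\label{exp}
C(n+1)\big(m^{\delta/4}+\log(m+n+2)\big)-c\,m^{\delta/16}|m-n|-n^{1+\delta}.
\ee
By Young's inequality, the first term is at most $n^{1+\delta}/2+C(1+m^{1/2})$. For $n\le m/2$ the second term is at most $-cm^{1+\delta/16}/2$. For $n>m/2$ we have $n^{1+\delta}/4\ge cm^{1+\delta}$. In both cases \eqref{exp} is at most
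\[
C-n^{1+\delta}/4-c\,m^{1+\delta/16}.
\]
Hence the sum of \eqref{step} over $n$ satisfies a bound of the form \eqref{D}, with $\delta$ replaced by $\delta/32$. The same holds for the adjoint, since \eqref{Hb} is symmetric in $m$ and $n$. Covariance is clear from the construction, so (i) follows. The estimate was made term by term, and iterating it proves (ii).

To prove (iii), we use a partition of unity and a translation. This allows us to assume that $f$ is supported in the right wedge and $f'$ in the left wedge. Put $X\equiv\Phi^\kappa(f)$ and $X'\equiv\Gamma^{\kappa'}\Phi^{\kappa'}(f')$, where $\Gamma^{\kappa'}$ is $\Gamma$ for the parameter $\kappa'$. We denote the adjoints on $\cD$ by a dagger. We claim that
\be\label{weak}
\langle X^\dagger\chi,W\psi\rangle=\langle\chi,WX\psi\rangle,\qquad\chi,\psi\in\cD,\ \ W\in\cM_L .
\ee
First let $W$ be a polynomial in fields $\phi_L(g)$, with $g$ given by \eqref{wedge} for the left wedge. For $\chi,\psi\in\cS$, \eqref{weak} then follows from Proposition~\ref{Prop:comm}. By \eqref{Hb} it extends to finite-particle vectors in $\cD$, and by the estimate just proved to all of $\cD$. Now $\phi_L(g)$ is bounded by $C\sqrt{n+1}$ on $\cH_n$. By \eqref{D}, a product of unitaries $\exp(i\phi_L(g))$ can thus be expanded on $\cD$ in a convergent power series. Since \eqref{weak} is linear and weakly continuous in $W$, the claim follows.

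By \eqref{weak}, the rules $W\psi\mapsto WX\psi$ and $W\chi\mapsto WX^\dagger\chi$ define mutually adjoint operators on the span of $\cM_L\cD$. They commute with $\cM_L$. So $X$ has a closed extension affiliated with $\cM_L'$, whose adjoint extends $X^\dagger$. Likewise, $\Phi'=\Gamma\Phi$ shows that $X'$ has such an extension affiliated with $\cM_R'$, and this algebra equals $\cM_L$ by \eqref{dual}.

Cutting off the polar decompositions, we approximate the two extensions and their adjoints on $\cD$ by bounded operators in $\cM_L'$ and $\cM_L$, resp. These commute, so that
\[
\langle X^\dagger\chi,X'\psi\rangle=\langle X'^\dagger\chi,X\psi\rangle,\qquad\chi,\psi\in\cD .
\]
The same holds with $X'$ and $X'^\dagger$ interchanged. Finally, $\Gamma^{\kappa'}$ commutes with all of the fields, because they conserve the charge. This proves (iii).
\end{proof}

The constants in the proof depend on $f$ only through its support and its derivative bounds, so the correlation functions are continuous on each Gevrey class. The spectrum condition and the uniqueness of the vacuum hold on $\cH$ by construction. On the subspace that the fields generate from $\Omega$, all of the Wightman axioms are therefore satisfied, with $\cJ$ as the space of test functions.

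\appendix

\section{The hyperbolic gamma function at the sine-Gordon coupling}

We use the properties of $G$ collected in \cite[Appendix~A]{HR14}. For the parameters \eqref{par}, we have $G(-x)=1/G(x)$ and
\be\label{Gde}
\frac{G(x+i\pi)}{G(x-i\pi)}=2\cosh\frac x\xi,\qquad\frac{G(x+i\pi\xi/2)}{G(x-i\pi\xi/2)}=2\cosh\frac x2 .
\ee
The function $K$ is even, with poles at $\pm i(\pi/2+p)$ and zeros at $\pm i(3\pi/2+\pi\xi+p)$, where $p\in2\pi\N+\pi\xi\N$. The poles with $p=0$ are simple. From \eqref{Gde} we obtain the second equation in \eqref{chain}, as well as
\be
\varphi(x)=2i\,\frac{G(x-ib/2-i\pi)}{G(x+ib/2+i\pi)},\qquad u(i\pi-x)=\frac{\s(x)}{\s(i\pi-x)}\,u(x).
\ee
The first formula gives the evenness and the poles of $\varphi$. The second one is equivalent to the crossing relation
\be\label{crossS}
\langle e_{d'}\otimes e_{a'},S(x+i\pi)\,e_a\otimes e_d\rangle=\langle e_d\otimes e_{-a'},S(-x)\,e_{-a}\otimes e_{d'}\rangle .
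\ee
For real $x$ the matrix $S(x)$ is symmetric, and $\overline{S(x)}=S(-x)=S(x)^{-1}$. The pole of $R$ at $i\pi$ is cancelled by a zero of $u$. Hence $S$ is holomorphic and bounded near the strip $0\le\im x\le\pi$ when $\xi>1$.

We turn to the symbols \eqref{symb}, using the notation \eqref{sigma}. The integral representation of $G$ says that $K$ has symbol
\[
-\frac{\sinh(A+B)}{\sinh A\sinh2B}=-\frac\sigma{\sinh B}.
\]
We define $h$ to be the function with symbol $\sigma/\sinh2B$. It is even, and it is holomorphic and nonzero for $|\im x|<\pi$. The first equation in \eqref{chain} is immediate. It continues $h$ meromorphically, without poles on the lines $\im x=\pm\pi$. In horizontal strips we have
\be\label{as}
|h(x)|^2\sim|K(x)|^{-1}\sim|w(x)|^{1/2}\sim\exp(\sigma_0|{\rm Re}\,x|),\qquad|{\rm Re}\,x|\to\infty .
\ee

For $0\le y\le\pi\lambda$, the function $|2\sinh((x+iy)/\lambda)|$ has symbol
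\[
\cosh\big(t(\pi\lambda/2-y)\big)/\sinh(\pi\lambda t/2).
\]
Therefore the symbols of $|w(x)|$, $|w(x+i\pi/2)|$ and $|w(x+i\pi)|$ are, in this order,
\be\label{ids}
\begin{gathered}
\coth B+\coth A=2\sigma\coth B,\qquad
\frac1{\sinh B}+\frac{\cosh(A-B)}{\sinh A}=\frac{\sigma+\tau}{\sinh B},\\
\coth B+\frac{\cosh(A-2B)}{\sinh A}=2\tau\coth B .
\end{gathered}
\ee
The three equalities follow from $\sigma-1=\sinh(B-A)/(2\sinh A\cosh B)$. Finally, for real $x$, \eqref{chain} implies
\[
|h(x+i\pi)|=\frac{w(x)^{1/2}}{h(x)},\qquad|K(x+i\pi)|=\frac1{K(x)\,|w(x+i\pi/2)|}.
\]
These two functions thus have symbols $\sigma\coth2B$ and $-\tau/\sinh B$, which completes the derivation of \eqref{M}.

\end{document}
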